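\documentclass[reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate,hyperref}
\allowdisplaybreaks[4]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}

\title[Self-similar coarsening with detailed balance]{Macroscopic limit and
self-similar coarsening for the coagulation--fragmentation equation with
detailed balance}
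\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the discrete coagulation--fragmentation equation for spherical
droplets above its critical mass. All binary reactions are present, the
coagulation rates are Brownian, and detailed balance holds with a surface
energy of order $l^{2/3}$. For every excess mass, the large-time scaling limits
of a solution solve an equation that contains both the
Lifshitz--Slyozov--Wagner drift and Smoluchowski's coagulation operator.
The initial data need no preparation, only a finite moment of order $4/3$.
If the excess mass is large compared with an explicit moment of the saturated
equilibrium, the limit equation has exactly one solution that starts from
droplets of size zero. In this regime every such solution of the discrete system
converges, after rescaling, to the same self-similar profile.
\end{abstract}

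\maketitle

\section{Introduction}

\subsection{The coagulation--fragmentation model}
A supersaturated vapour or solution stores its excess mass in droplets, which
then coarsen in two ways. Large droplets take molecules from small ones, which is
Ostwald ripening, and droplets meet by Brownian motion and merge. The standard
kinetic model containing both mechanisms consists of the reactions
$X_i+X_j\rightleftharpoons X_{i+j}$ between clusters of $i$ and $j$ monomers.
The density $n_l(t)$ of clusters of size $l$ obeys
\begin{equation}\label{e:CF}
 \dot n_l=\frac12\sum_{i+j=l}J_{ij}-\sum_{j\ge1}J_{lj},\qquad
 J_{ij}=a_{ij}n_in_j-b_{ij}n_{i+j},
\end{equation}
and the mass $\varrho_0=\sum_l ln_l$ is conserved. Keeping only the reactions
with $\min\{i,j\}=1$ gives the Becker--D\"oring equation. We keep all of them
and use the classical rates for spheres in three dimensions.

\begin{assumption}[Rates]\label{ass:rates}
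The coagulation rates are $a_{ij}=K(i,j)$, where
\[
 K(x,y):=(x^{1/3}+y^{1/3})(x^{-1/3}+y^{-1/3})
\]
is Smoluchowski's kernel \cite{Smo}. The fragmentation rates are given by
detailed balance, $b_{ij}\omega_{i+j}=a_{ij}\omega_i\omega_j$, where
$\omega_l>0$ and, for some $\sigma\in(0,\infty)$,
\[
 \sigma_l:=\log(\omega_l/\omega_{l+1})\quad\text{satisfies}\quad
 l^{1/3}\sigma_l\to\sigma .
\]
\end{assumption}

The assumption covers the droplet model
$\omega_l=Cl^{-\tau}\exp(-\frac32\sigma l^{2/3})$. It also covers the saturated
Becker--D\"oring equilibrium of \cite{Sch} with $\alpha=\gamma=\frac13$, for
which $\sigma=q/z_s$. The equilibria $z^l\omega_l$ have finite mass exactly for
$z\le1$, so the critical mass is $\varrho_s:=\sum_l l\omega_l$. Throughout, the
excess mass $\bar\varrho:=\varrho_0-\varrho_s$ is positive.

On $\cM:=\{n\ge0:\sum_l ln_l=\varrho_0\}$ the free energy and its dissipation are
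\[
 \cF(n):=\sum_l\omega_l\,\psi\Big(\frac{n_l}{\omega_l}\Big),\qquad
 \cD(n):=\frac12\sum_{i,j}\Phi(a_{ij}n_in_j,\,b_{ij}n_{i+j}),
\]
where $\psi(a)=a\log a-a+1$ and $\Phi(a,b)=(a-b)(\log a-\log b)$. Since
\begin{equation}\label{e:Fupper}
 0\le\omega_l\psi(n_l/\omega_l)\le\omega_l+Cl^{2/3}n_l\qquad\text{on }\cM,
\end{equation}
$\cF$ is bounded, and continuous under componentwise convergence with bounded
mass. By a \emph{solution} of \eqref{e:CF} we mean a componentwise continuous
curve in $\cM$ that satisfies the equation in integrated form and the
energy--dissipation inequality
\begin{equation}\label{e:EDI}
 \cF(n(t))+\int_s^t\cD(n(\tau))\dd\tau\le\cF(n(s)),\qquad 0\le s\le t .
\end{equation}
Solutions exist for all data in $\cM$. Indeed, for $a_{ij}\le C(i+j)$, Ball and
Carr \cite{BC} obtain global mass-conserving solutions as componentwise limits
of the truncated systems. The energy identity of those systems gives
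\eqref{e:EDI}, because $\cF$ is continuous and $\cD$ is lower semicontinuous.

That supercritical solutions lose their excess mass to infinitely large clusters
was proved in \cite{BCP} for the Becker--D\"oring equation. Under various
hypotheses on the rates and the data it was extended to \eqref{e:CF} in
\cite{CdC,Can}. These results do not say how the excess mass is distributed.
That is the subject of this paper.

\subsection{The macroscopic limit}
For the Becker--D\"oring equation, Penrose \cite{Pen} found by formal
asymptotics that the large clusters follow the equation of Lifshitz, Slyozov
and Wagner (LSW) \cite{LS,Wag}. Niethammer \cite{Nie} proved this, and
Schlichting \cite{Sch} extended the convergence to the gradient structures.
It is observed in \cite[Appendix A]{Sch} that the full system \eqref{e:CF} is a
gradient flow of the same type, which raises the question of its macroscopic
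limit.

We show that this limit is not the LSW equation. In suitable units it is
\begin{equation}\label{e:mac}
 \partial_tf+\eps\,\partial_x\big((u(t)x^{1/3}-1)f\big)=Q(f,f),\qquad
 u=\frac{\int f\dd x}{\int x^{1/3}f\dd x},
\end{equation}
where $Q$ is Smoluchowski's coagulation operator with kernel $K$ and
$\int xf\dd x=1$. The microscopic model enters only through the number
\begin{equation}\label{e:eps}
 \eps:=\frac{\sigma}{\varrho_0-\varrho_s}\sum_{j\ge1}j^{5/3}\omega_j .
\end{equation}
It is well known in physics that the two mechanisms give the same growth law
\cite{Sig}. Equations combining a Lifshitz--Slyozov drift with coagulation go
back to \cite{LS}. For other kernels, their Cauchy problem is studied in
\cite{Lau}, and self-similar profiles for weak coagulation are constructed in
\cite{HNV}.

\subsection{Self-similarity}
Coarsening theory predicts that the droplet distribution forgets its initial
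state and becomes self-similar. For the LSW equation alone this is false: the
long-time behaviour depends on the data near the end of their support \cite{NP}.
The selection of a profile by the discrete dynamics is analysed formally in
\cite{Vel}, and for a simplified diffusive model in \cite{CD}. For pure
coagulation, convergence to self-similarity is proved in \cite{MP} for the
solvable kernels and in \cite{CT} for small bounded perturbations of the
constant kernel. Uniqueness of profiles for small, possibly unbounded,
perturbations is proved in \cite{NTV,Thr}. None of these results applies to
\eqref{e:CF} or \eqref{e:mac}.

Our main result confirms the prediction for \eqref{e:CF} whenever
$\eps\le\eps_0$, where $\eps_0>0$ is a universal constant. This is the regime of
a large excess mass, or of a sparingly soluble substance. The initial data are
arbitrary apart from a moment condition. In particular they may consist of
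monomers only, and they may pass through metastable states.

\subsection{Passage to the limit and uniqueness}
The proof has two independent parts. The first is a compactness theorem, valid
for all $\eps$. As in \cite{Nie,Sch}, fluxes are estimated by the dissipation.
The monomer reactions are used to control the small clusters, as in
\cite{JN,CEL,Sch}. We combine this with a lower bound for $\cD$ in terms of
$\cF$ and of the moment of order $4/3$. The growth of that moment is in turn
controlled by $\cD$, and the two bounds together fix the coarsening scale.

The second part shows that \eqref{e:mac} has only one solution emerging from
size zero. We argue by duality, with test functions whose second derivative is
bounded. This is the idea of Zolotarev's metrics \cite{Zol}; related distances
are used for coagulation equations in \cite{FL,CLT}. Because $K$ is singular, we
propagate a bound for $(\phi/x)'$ together with the bound for $\phi''$. The LSW
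drift is a singular perturbation of this estimate, since it carries droplets to
size zero, where they disappear. It imposes a nonlocal boundary condition on the
dual problem and requires a separate estimate in a boundary layer.

\subsection*{Outline}
Section~\ref{S:main} explains the scaling and states the results.
Section~\ref{S:mac} proves uniqueness for \eqref{e:mac}. Section~\ref{S:limit}
contains the a priori estimates for \eqref{e:CF} and the passage to the limit.
Appendix~\ref{S:app} proves an elementary inequality for the kernel.

\section{Main results}\label{S:main}

\subsection{Heuristics and scaling}
Suppose that the droplets have size of order $\lambda\gg1$. Their number density
is then of order $\bar\varrho/\lambda$. Since $K$ is homogeneous of degree zero,
a droplet meets another one after a time of order $\lambda/\bar\varrho$.

The small clusters should be close to an equilibrium with supersaturation of
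order $\lambda^{-1/3}$, say $n_j\approx\omega_j(1+j\sigma u\lambda^{-1/3})$.
A droplet of size $i=\lambda x$ absorbs $j$-clusters at the rate $a_{ij}n_j$,
where $a_{ij}\approx(i/j)^{1/3}$. It emits them at a rate close to
$a_{ij}\omega_j(1+j\sigma i^{-1/3})$. Its size therefore changes with the speed
\[
 \sum_j j\,(i/j)^{1/3}\,j\sigma\omega_j\,(u\lambda^{-1/3}-i^{-1/3})
 =\eps\bar\varrho\,(ux^{1/3}-1).
\]
So both mechanisms act on the time scale $\lambda/\bar\varrho$, and $\eps$ is the
ratio of their strengths. This leads to \eqref{e:mac}.

For a measure $f$ on $(0,\infty)$ and a function $\phi$ we write
\[
 M_k(f):=\int x^k\dd f,\qquad \Delta\phi(x,y):=\phi(x+y)-\phi(x)-\phi(y).
\]

\begin{definition}[Coarsening solutions]\label{def:sol}
Let $\eps>0$. A vaguely continuous family $(f_t)_{t>0}$ of nonnegative measures
on $(0,\infty)$ is a \emph{coarsening solution} of \eqref{e:mac} if the following hold.
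\begin{enumerate}[(i)]
\item $M_1(f_t)=1$, $\sup_{t>0}t^{-1/3}M_{4/3}(f_t)<\infty$, and
$t\mapsto M_0(f_t)$ is locally integrable on $(0,\infty)$.
\item With $u:=M_0(f_t)/M_{1/3}(f_t)$, for all $\phi\in C^1([0,\infty))$ with
$\phi(0)=0$ and bounded derivative,
\begin{equation}\label{e:weak}
 \frac{\mathrm d}{\mathrm dt}\int\phi\dd f_t=\eps\int(ux^{1/3}-1)\phi'\dd f_t
 +\frac12\iint K\,\Delta\phi\dd f_t\dd f_t
\end{equation}
holds in integrated form on $(0,\infty)$.
\end{enumerate}
\end{definition}

The bound on $M_{4/3}$ says that all the mass sits at size zero at $t=0$.
The class of coarsening solutions is invariant under the scaling
\begin{equation}\label{e:scaling}
 \int\phi\dd f^{(\lambda)}_t:=\lambda\int\phi(x/\lambda)\dd f_{\lambda t},
 \qquad\lambda>0 .
\end{equation}

\subsection{Convergence to the macroscopic equation}

\begin{theorem}[Macroscopic limit]\label{thm:limit}
Let Assumption~\ref{ass:rates} hold, and let $n$ be a solution of \eqref{e:CF}
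with $\varrho_0>\varrho_s$ and $\sum_l l^{4/3}n_l(0)<\infty$. Every sequence
$\lambda\to\infty$ has a subsequence along which, for some coarsening solution
$f$ of \eqref{e:mac} with $\eps$ given by \eqref{e:eps},
\begin{equation}\label{e:conv}
 \sum_l\varphi\Big(\frac l\lambda\Big)\,l\,n_l\Big(\frac{\lambda t}{\bar\varrho}\Big)
 \to\varrho_s\varphi(0)+\bar\varrho\int\varphi(x)\,x\dd f_t
\end{equation}
for all $t>0$ and all bounded continuous $\varphi$ on $[0,\infty)$.
Along the same subsequence the small clusters are quasistationary: for each $j$,
\begin{equation}\label{e:quasi}
 \lambda^{1/3}\Big(\frac{n_j(\lambda t/\bar\varrho)}{\omega_j}-1\Big)
 \rightharpoonup j\sigma u(t)\qquad\text{weakly in }L^2_{\rm loc}(0,\infty).
\end{equation}
\end{theorem}

\subsection{Self-similar coarsening}

\begin{theorem}[Uniqueness]\label{thm:unique}
There is a universal constant $\eps_0>0$ such that, for $0<\eps\le\eps_0$,
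equation \eqref{e:mac} has exactly one coarsening solution. It is self-similar:
$\int\phi\dd f_t=t^{-1}\int\phi(tx)\dd g_\eps$ for a measure $g_\eps$ with
$M_1(g_\eps)=1$ and $M_0(g_\eps)+M_2(g_\eps)<\infty$.
\end{theorem}

Together the two theorems give the main result.

\begin{theorem}[Self-similar coarsening]\label{thm:main}
Let Assumption~\ref{ass:rates} hold, and suppose that
\[
 \varrho_0\ge\varrho_s+\frac{\sigma}{\eps_0}\sum_{j\ge1}j^{5/3}\omega_j .
\]
Then every solution of \eqref{e:CF} with mass $\varrho_0$ and
$\sum_l l^{4/3}n_l(0)<\infty$ satisfies
\[
 \lim_{t\to\infty}\sum_l\varphi\Big(\frac{l}{\bar\varrho t}\Big)\,l\,n_l(t)
 =\varrho_s\varphi(0)+\bar\varrho\int\varphi(x)\,x\dd g_\eps
\]
for all bounded continuous $\varphi$ on $[0,\infty)$. Moreover, for each $j$,
\[
 \lim_{T\to\infty}\frac1T\int_T^{2T}(\bar\varrho t)^{1/3}
 \Big(\frac{n_j(t)}{\omega_j}-1\Big)\dd t
 =j\sigma\,\frac{M_0(g_\eps)}{M_{1/3}(g_\eps)} .
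\]
\end{theorem}

\begin{remark}
The profile depends on the surface energy, on the small clusters and on the mass
only through $\eps$. We do not compute $\eps_0$, and the proof gives a very small
value. For $\eps>\eps_0$ we prove only Theorem~\ref{thm:limit}; we make no claim
that the scaling limits are then self-similar.
\end{remark}

\section{The macroscopic equation and its dual}\label{S:mac}

In this section $0<\eps\le1/200$, and $c,C$ denote positive universal constants
unless stated otherwise. We use the bounds
\begin{equation}\label{e:K}
\begin{gathered}
 4\le K(x,y)\le4(x/y)^{1/3}\quad\text{for }y\le x,\qquad
 K\min\{x,y\}\le4x^{2/3}y^{1/3},\\
 K\,xy\le4xy+\tfrac19(x-y)^2 .
\end{gathered}
\end{equation}
For the last one put $s=(x/y)^{1/6}$. Then $K-4=(s-s^{-1})^2$, and
$|s^3-s^{-3}|\ge3|s-s^{-1}|$.

\subsection{Moment estimates}

\begin{lemma}\label{lem:moments}
Every coarsening solution satisfies, for all $t>0$,
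\[
 M_0(f_t)\le\frac1{2t},\qquad M_2(f_t)\le4.28\,t,\qquad
 \int(x+\eps t)^{-1/3}\dd f_t\le Ct^{-4/3}.
\]
In particular $M_{1/3}(f_t)\ge ct^{-2/3}$ and $u(t)\le Ct^{-1/3}$.
\end{lemma}

\begin{proof}
The measure $(ux^{1/3}-1)f_t$ has total mass zero and changes sign once, from
negative to positive. So the drift term in \eqref{e:weak} is nonpositive for
concave $\phi$. Take $\phi=1-e^{-px}$, for which $\Delta\phi=-\phi(x)\phi(y)$.
As $K\ge4$, the function $B=\int\phi\dd f_t$ satisfies $\dot B\le-2B^2$, whence
$B\le1/(2t)$. Letting $p\to\infty$ gives the bound on $M_0$. It also shows that
$\iint K\dd f_t\dd f_t$ is locally integrable in time.

By H\"older's inequality, $M_{1/3}\ge M_{4/3}^{-2}$, $M_{4/3}^3\le M_2$ and
$M_{2/3}^3\le M_0$. Test with $\phi_R(x)=\int_0^x2\min\{z,R\}\dd z$, for which
$\Delta\phi_R\le2xy$. This gives
\begin{equation}\label{e:M2}
 \frac{\mathrm d}{\mathrm dt}\int\phi_R\dd f_t
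 \le\iint Kxy\dd f_t\dd f_t+2\eps M_0M_{4/3}^3 .
\end{equation}
The double integral equals $2+2M_{2/3}M_{4/3}$. So the right-hand side is bounded
on $(0,\infty)$ by Definition~\ref{def:sol}(i). Since
$\phi_R\le2R^{2/3}x^{4/3}$, we have $\int\phi_R\dd f_t\to0$ as $t\to0$. Hence
$M_2(f_t)/t$ is bounded. Now \eqref{e:M2} and \eqref{e:K} yield
\[
 \dot M_2\le\frac{34}9+\Big(\frac29+2\eps\Big)M_0M_2
 \le\frac{34}9+\Big(\frac19+\eps\Big)\frac{M_2}t .
\]
Integrating from $s$ to $t$ and letting $s\to0$, we find
$M_2\le34t/(8-9\eps)\le4.28t$. The bounds on $M_{1/3}$ and $u$ follow.

By \eqref{e:scaling} it suffices to prove the remaining bound at $t=1$. Let
$\phi=(x+\eps)^{-1/3}$ and $Z=\int\phi\dd f_t$. Test with
$\phi-\phi(0)e^{-px}$ and let $p\to\infty$. The second summand is concave, so its
drift term can be dropped. Moreover $\eps|\phi'|\le\phi/3$, and
$\Delta\phi\le-\frac12(\phi(x)+\phi(y))$ because $\phi$ decreases. On
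$[\frac12,1]$ we obtain, in integrated form,
\[
 \dot Z\le\frac Z3-\frac12M_{1/3}\int x^{-1/3}\phi\dd f_t
 \le\frac Z3-\frac{M_{1/3}}{2M_0}Z^2\le\frac Z3-cZ^2 .
\]
Thus $Z(1)\le C$.
\end{proof}

\subsection{Contraction by coagulation}
To a function $\phi\in W^{2,\infty}_{\rm loc}(0,\infty)$ we always associate
\[
 r:=\phi'',\qquad v:=(\phi/x)' .
\]
Both vanish for linear $\phi$, which reflects the conservation of mass. The
following pointwise estimate is proved in Appendix~\ref{S:app}. Let
\[
 \Psi(y):=1-(1-y/4)_+^2 .
\]

\begin{lemma}\label{lem:kernel}
Let $A,B\ge0$. Suppose that $|r(z)|\le A+\frac43Bz^{-4/3}$ and
$|v(z)|\le\frac12A+Bz^{-4/3}$ for all $z>0$. Then, at $x=1$ and for all $y>0$,
\begin{align*}
 \big|\partial_x(K\Delta\phi/x)+3Kv(1)\big|
 &\le3K\big(\tfrac12A+B\big)+A\big(\tfrac18+\tfrac13y^{4/3}\big)
   +B\big(1-\tfrac{17}4\Psi(y)\big),\\
 \big|\partial_x^2(K\Delta\phi)+3Kr(1)\big|
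 &\le3K\big(A+\tfrac43B\big)+A\big(\tfrac13+\tfrac13y^{4/3}\big)
   +\tfrac43B\big(\tfrac13-\tfrac{17}6\Psi(y)\big).
\end{align*}
\end{lemma}

For a measure $\nu$ we define the dual coagulation operator and two weights,
\[
 L_\nu\phi(x):=\int K(x,y)\Delta\phi(x,y)\dd\nu(y),\quad
 W(x):=1+\tfrac{16}3x^{-4/3},\quad V(x):=\tfrac12+4x^{-4/3}.
\]

\begin{proposition}\label{prop:contraction}
Let $\nu$ have compact support in $(0,\infty)$ and satisfy
\begin{equation}\label{e:class}
 M_0(\nu)\le\tfrac12,\qquad|M_1(\nu)-1|\le10^{-3},\qquad M_2(\nu)\le4.3\,M_1(\nu).
\end{equation}
If $|r|\le W$ and $|v|\le V$, then, with $\Lambda(x):=3\int K(x,y)\dd\nu(y)$,
\begin{align*}
 |(L_\nu\phi/x)'+\Lambda v|&\le(\Lambda+0.99)V+xV',\\
 |(L_\nu\phi)''+\Lambda r|&\le(\Lambda+0.99)W+xW'.
\end{align*}
\end{proposition}

The point is that $0.99<1$. The exponent $1$ is the one that is neutral under the
scaling \eqref{e:scaling}.

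\begin{proof}
Apply Lemma~\ref{lem:kernel} to $z\mapsto x^{-2}\phi(xz)$, with $A=1$,
$B=4x^{-4/3}$ and $y/x$ in place of $y$, and integrate with respect to $\nu$.
The function $\Psi(y)/y$ is convex and decreasing. Jensen's inequality for the
probability measure $y\nu/M_1$ therefore gives
\[
 \int\Psi(y/x)\dd\nu\ge0.232\,(1-G(x)),\qquad G(x):=(1-1.075/x)_+^2 ,
\]
and also $\frac13M_{4/3}\le0.544$. Furthermore
\[
 \sup_{x>0}x^{-4/3}G(x)=1.075^{-4/3}\big(\tfrac25\big)^{4/3}\big(\tfrac35\big)^2<0.1 .
\]
Hence
\begin{align*}
 |(L_\nu\phi/x)'+\Lambda v|-\Lambda V
 &\le\tfrac1{16}+x^{-4/3}\big[0.544+4\big(\tfrac12-0.986(1-G)\big)\big]\\
 &\le0.46-1.4\,x^{-4/3},\\
 |(L_\nu\phi)''+\Lambda r|-\Lambda W
 &\le\tfrac16+x^{-4/3}\big[0.544+\tfrac{16}3\big(\tfrac16-0.657(1-G)\big)\big]\\
 &\le0.52-2\,x^{-4/3}.
\end{align*}
On the other hand, $0.99V+xV'\ge0.495-1.38x^{-4/3}$ and
$0.99W+xW'\ge0.99-1.84x^{-4/3}$.
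\end{proof}

\subsection{The dual problem}
Let $f$ and $\tilde f$ be coarsening solutions with the same $\eps$. Set
\[
 \mu:=f-\tilde f,\qquad\bar f:=\tfrac12(f+\tilde f),\qquad
 U(t,x):=\tfrac12(u+\tilde u)x^{1/3}-1 .
\]
The difference of the two drift fluxes is $U\mu+(u-\tilde u)x^{1/3}\bar f$. Its
total mass is zero, which determines $u-\tilde u$. Subtracting the two weak
formulations, we obtain
\begin{equation}\label{e:diff}
 \frac{\mathrm d}{\mathrm dt}\int\phi\dd\mu_t
 =\int\big[L_{\bar f_t}\phi+\eps U(\phi'-\bar p_t(\phi))\big]\dd\mu_t,\qquad
 \bar p_t(\phi):=\frac{\int y^{1/3}\phi'\dd\bar f_t}{M_{1/3}(\bar f_t)} .
\end{equation}
Since $\int x\dd\mu_t=0$, we may add linear functions to $\phi$. We will use this
freedom to keep $\bar p_t(\phi_t)$ equal to zero, up to a regularization.

Fix $0<t_0<T$. Let $\chi:[0,\infty)\to[0,1]$ be smooth, with $\chi=1$ on $[0,1]$
and $\chi=0$ on $[2,\infty)$. For small $\eta>0$ let $\rho_\eta$ be a smooth
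probability density on $[-\eta,\eta]$. Put
$\chi^\eta(y):=\chi(\eta y)(1-\chi(y/\eta))$ and define $\nu_t$ by
\[
 \int\varphi\dd\nu_t:=\int S_\eta\varphi\dd\bar f_t,\qquad
 S_\eta\varphi(y):=\int(\chi^\eta\varphi)(ye^s)\rho_\eta(s)\dd s .
\]
Then $\nu_t$ has a smooth density supported in $[\eta,R]$, where $R:=2/\eta$.
By \eqref{e:weak} this density is Lipschitz in $t\in[t_0,T]$. Let $\eta$ be small,
depending on $t_0$ and $T$. By Lemma~\ref{lem:moments}, each $\nu_t$, rescaled to
time $1$ by \eqref{e:scaling}, then satisfies \eqref{e:class} and
\begin{equation}\label{e:nu}
 M_{1/3}(\nu)\ge c,\qquad\int(y+\eps)^{-1/3}\dd\nu\le C .
\end{equation}

From now on $r$ is bounded and $\phi(x)=\int_0^x(x-z)r(z)\dd z$. Let
$\chi_R:=\chi(\cdot/R)$ and
\begin{align*}
 \pi_t(\phi)&:=\int y^{1/3}\phi'\dd\nu_t,\qquad
 \cL_t\phi:=L_{\nu_t}\phi-\pi_t(\phi)x^{2/3}+\eps U\phi',\\
 \gamma_t(\phi)&:=\frac1{M_{1/3}(\nu_t)}
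 \Big(\int y^{1/3}\phi'\,\partial_t\nu_t\dd y-\int y^{1/3}(\cL_t\phi)'\dd\nu_t\Big).
\end{align*}
The most singular part of $L_{\nu_t}\phi$ is $x^{-1/3}\Gamma$, where
\begin{equation}\label{e:Gamma}
 \Gamma(x):=\int y^{1/3}\Delta\phi(x,y)\dd\nu_t(y),\qquad
 \Gamma(0)=0,\quad\Gamma'(0)=\pi_t(\phi).
\end{equation}
So the term $-\pi_t(\phi)x^{2/3}$ in $\cL_t$ removes the leading singularity at
$x=0$. We write
\[
 (\chi_R\cL_t\phi)''=\eps\chi_RU\,\partial_xr+\cA_tr ,
\]
where $\cA_tr$ contains no derivative of $r$.

\begin{lemma}[Existence of dual solutions]\label{lem:exist}
Let $r_T$ be bounded with bounded support, and suppose that $\pi_T(\phi_T)=0$.
Then there is a bounded function $r$ on $[t_0,T]\times(0,\infty)$ that solves,
along characteristics,
\begin{equation}\label{e:dualr}
 -\partial_tr=\eps\chi_RU\partial_xr+\cA_tr,\qquad
 \eps r(t,0)=2\int\phi_t'\dd\nu_t+\gamma_t(\phi_t),\qquad r(T)=r_T .
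\end{equation}
The associated function $\phi$ satisfies
\begin{equation}\label{e:dual}
 -\partial_t\phi=\chi_R\cL_t\phi+\gamma_t(\phi)\,x,\qquad\pi_t(\phi_t)=0 .
\end{equation}
\end{lemma}

\begin{proof}
Here constants may depend on $\eps,\eta,t_0,T$. By \eqref{e:Gamma},
$|\cA_tr(x)|\le C(1+x^{-2/3})\|r\|_\infty$. Since $\nu_t$ and $\partial_t\nu_t$
have bounded densities supported in $[\eta,R]$, the boundary value in
\eqref{e:dualr} is bounded by $C\|r\|_{L^1(0,2R)}$.

The characteristics $\dot X=\eps\chi_RU(t,X)$ move towards $0$ with speed at
least $\eps/2$ when they are close to $0$. Over a time interval of length
$\delta\le1$, the integral of $1+X^{-2/3}$ is thus at most $C\delta^{1/3}$, and
the boundary value affects only $x\le C\delta$. Consider the map that sends $r$
to the solution of the transport problem with source and boundary value computed
from $r$. For small $\delta$ it is a contraction in the norm
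$\sup_t\big(\|r_t\|_{L^1(0,2R)}+\delta^{1/6}\|r_t\|_\infty\big)$. Iterating over
time intervals gives $r$.

At $x=0$ we have $\cL_t\phi=0$ and
$(\cL_t\phi)'=2\int\phi'\dd\nu_t-\eps r(t,0)=-\gamma_t(\phi)$. Integrating
\eqref{e:dualr} twice in $x$ therefore gives the equation in \eqref{e:dual}.
Since $\chi_R=1$ on the support of $\nu_t$, the definition of $\gamma_t$ now gives
$\frac{\mathrm d}{\mathrm dt}\pi_t(\phi_t)=0$.
\end{proof}

The drift does not preserve the bound $|r|\le W$ near $x=0$. We therefore lower
the weight in a boundary layer. Let $x_0:=\eps^{4/5}$, so that
\begin{equation}\label{e:x0}
 x_0^{4/3}\ll\eps\ll x_0\qquad\text{as }\eps\to0 .
\end{equation}
With $W_0:=W(x_0)$ and $\theta:=0.995$, define
\[
 \hat W(x):=\begin{cases}W_0\big(\frac9{10}+\frac1{10}(x/x_0)^{1/3}\big),&x\le x_0,\\
 W(x),&x\ge x_0,\end{cases}
 \qquad
 \|\phi\|_t:=t^\theta\sup_{x>0}\max\Big\{\frac{|r(x)|}{\hat W(x/t)},\frac{|v(x)|}{V(x/t)}\Big\}.
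\]
Note that $\hat W\le\min\{W,W_0\}$.

\begin{proposition}[Estimate for dual solutions]\label{prop:dual}
There is a universal $\eps_0\in(0,1/200]$ such that, for $\eps\le\eps_0$ and all
sufficiently small $\eta$, the solution of Lemma~\ref{lem:exist} satisfies
\[
 \|\phi_t\|_t\le\|\phi_T\|_T\qquad\text{for }t_0\le t\le T .
\]
\end{proposition}

\begin{proof}
Steps 1--3 concern a fixed time. By scaling we take this time to be $1$ and
suppose that $\|\phi\|_1\le1$. We drop the time index and recall that
$\pi(\phi)=0$. Put $\Lambda:=3\chi_R\int K\dd\nu$.

\emph{Step 1: The boundary value.}
The bound $|r|\le W$ gives $|\phi'(y)-\phi'(1)|\le C(y^{-1/3}+y)$. Integrating
against $y^{1/3}\nu$ and using $\pi(\phi)=0$, we get $|\phi'(1)|\le C$. Since also
$|\phi'(y)|\le W_0y$, it follows that
\begin{equation}\label{e:Pi}
 |\phi'(y)|+y|r(y)|\le C\Pi(y),\qquad\Pi(y):=y(y+x_0)^{-4/3}+y .
\end{equation}
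By Lemma~\ref{lem:moments} and \eqref{e:nu}, the function $(1+y^{1/3})\Pi$ has
integral at most $C$ with respect to each of $f,\tilde f,\nu$. Because
$\eps\le x_0$, the same is true of $\eps(1+y^{1/3})y^{-2/3}\Pi$.

We have $\Pi(z)\le C\Pi(y)$ for $y\le z\le2y$, and $\int_0^y\Pi\le Cy\Pi(y)$.
So \eqref{e:Pi} implies
\[
 |\Delta\phi|+x|\partial_x\Delta\phi|\le C\min\{x,y\}\,(\Pi(x)+\Pi(y)).
\]
With \eqref{e:K} and $x|\partial_xK|\le K$ this gives
\begin{equation}\label{e:Lprime}
 |(\cL\phi)'(x)|\le Cx^{-1/3}(1+\Pi(x))+C\eps(1+x^{1/3})\Pi(x)/x .
\end{equation}
Hence $\int y^{1/3}|(\cL\phi)'|\dd\nu\le C$.

The integral $\int y^{1/3}\phi'\partial_t\nu\dd y$ is the average of the
right-hand sides of \eqref{e:weak} for $f$ and $\tilde f$, with the test function
$\varphi=S_\eta(y^{1/3}\phi')$. This function satisfies
$|\varphi|+y|\varphi'|\le Cy^{1/3}\Pi$. So the drift terms are bounded by $C$.
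For $y\le x$,
\[
 K|\Delta\varphi|\le C\Big(\frac xy\Big)^{1/3}\big(y^{1/3}\Pi(y)+yx^{-2/3}\Pi(x)\big)
 \le C\big(x^{1/3}\Pi(y)+y^{1/3}\Pi(x)\big),
\]
so the coagulation terms are bounded by $C$ as well. Thus $|\gamma(\phi)|\le C$.
By \eqref{e:dualr} and \eqref{e:x0}, for small $\eps$,
\begin{equation}\label{e:bdry}
 |r(0)|\le C/\eps\le\tfrac12\hat W(0).
\end{equation}
Moreover $x^2v(x)=\int_0^xzr(z)\dd z$, so that
\begin{equation}\label{e:vlayer}
 |v(x)|\le\tfrac12W_0\le\tfrac34V(x)\qquad\text{for }x\le x_0 .
\end{equation}

\emph{Step 2: Outside the boundary layer.}
We claim that, for $x>x_0$,
\begin{align}
 |\cA r+\Lambda r|&\le(\Lambda+\theta)\hat W+(x-\eps\chi_RU)\hat W',\label{e:superr}\\
 |(\chi_R\cL\phi/x)'+\Lambda v|&\le(\Lambda+\theta)V+xV'.\label{e:superv}
\end{align}
The terms coming from $L_\nu$ are covered by
Proposition~\ref{prop:contraction}, with $0.99$ in place of $\theta$. The factor
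$\chi_R$ does no harm there, since $0.99W+xW'$ and $0.99V+xV'$ are positive for
$x\ge R$. By \eqref{e:Pi}, the terms coming from the drift satisfy
\[
 \eps\big(|2U'r+U''\phi'|+|UW'|+|(U\phi'/x)'|\big)
 \le C\eps\,\frac{1+x^{1/3}}x\,V\le C\frac{\eps}{x_0}V .
\]
By \eqref{e:Lprime}, the terms containing a derivative of $\chi_R$ tend to zero
uniformly as $\eta\to0$. For small $\eps$ and $\eta$ these errors are at most
$(\theta-0.99)V$, and $V\le W$. This proves the claim.

\emph{Step 3: Inside the boundary layer.}
We show that \eqref{e:superr} holds for $x<x_0$ too. There $\chi_R=1$ and
$U\le-\frac12$. So it suffices to prove
\begin{equation}\label{e:goal}
 |\cA r+\Lambda r|-\Lambda\hat W\le\frac\eps2\hat W'
 =\frac{\eps W_0}{60\,x_0^{1/3}}\,x^{-2/3}.
\end{equation}
Write $\cA r=T_1+T_2+T_3$, where
\begin{align*}
 T_1&:=(x^{-1/3}\Gamma)'',\qquad
 T_2:=\int\big(2+(x/y)^{1/3}\big)\big(r(x+y)-r(x)\big)\dd\nu(y),\\
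 T_3&:=\int y^{-1/3}\big(\tfrac23x^{-2/3}\partial_x\Delta\phi
 -\tfrac29x^{-5/3}\Delta\phi\big)\dd\nu(y)+\eps(2U'r+U''\phi').
\end{align*}
We have $\Gamma''=-M_{1/3}(\nu)r+e$, where $e(x):=\int y^{1/3}r(x+y)\dd\nu(y)$
satisfies $|e|\le Cx_0^{1/3}W_0$. Since $\Gamma(0)=\Gamma'(0)=0$,
\[
 T_1=x^{-1/3}\Gamma''(x)-x^{-7/3}\int_0^x\big(\tfrac29x+\tfrac49z\big)\Gamma''(z)\dd z .
\]
The last term is at most $\frac49x^{-1/3}\sup_{(0,x_0)}|\Gamma''|$ in absolute value.

For $T_2$ we use $\hat W(x+y)-\hat W(x)\le W_0\min\{1,y/x\}$, which gives
\[
 \int\big(2+(x/y)^{1/3}\big)\big(\hat W(x+y)-\hat W(x)\big)\dd\nu\le CW_0 .
\]
For $T_3$ we use
\[
 |\partial_x\Delta\phi|+\frac{|\Delta\phi|}x\le2\int_0^y\min\{W,W_0\}\dd z
 \le C\big(W_0\min\{y,x_0\}+y\big)
\]
and $y^{-1/3}\min\{y,x_0\}\le Cx_0(y+\eps)^{-1/3}$. With \eqref{e:nu} and
$|\phi'(x)|\le W_0x$ we get $|T_3|\le Cx_0x^{-2/3}W_0$.

The explicit multiples of $r(x)$ in $T_1$ and $T_2$ add up to
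$-r(x)\int K\dd\nu$, and $\int K\dd\nu\le\Lambda$. As $\hat W\ge\frac9{10}W_0$ in
the layer, we conclude that
\[
 |\cA r+\Lambda r|-\Lambda\hat W\le W_0\Big[
 -\Big(\big(\tfrac9{10}-\tfrac49\big)M_{1/3}(\nu)-Cx_0^{1/3}\Big)x^{-1/3}
 +C+Cx_0x^{-2/3}\Big].
\]
For small $x_0$ the first two terms in the bracket have a negative sum. The
third one obeys \eqref{e:goal} by \eqref{e:x0}. The smallness conditions in
Steps 1--3 determine $\eps_0$.

\emph{Step 4: Comparison.}
Let $S:=\sup_{[t_0,T]}\|\phi_t\|_t$, which is finite, and let
$S':=\max\{\|\phi_T\|_T,\frac34S\}\le S$. Put $w(t,x):=t^{-\theta}\hat W(x/t)$.
Follow the characteristic $X$ from $(t,x)$ forward, up to the time $s_*$ at which
it reaches $X=0$ or $s=T$. Along $X$ we have $-\dot r=\cA r$. In the original
variables, \eqref{e:superr} reads $|\cA r+\Lambda r|\le S(\Lambda w-\dot w)$.
By \eqref{e:bdry}, $|r|\le S'w$ at time $s_*$. Variation of constants gives
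\[
 |r(t,x)|\le Sw(t,x)-(S-S')\,e^{-\int_t^{s_*}\Lambda}\,w(s_*,X(s_*)).
\]
Here $\Lambda\le C_\eta(1+x^{-1/3})$ has bounded integral along characteristics,
and $w$ is bounded above and away from zero. So $|r|/w\le S-\vartheta(S-S')$ for
some $\vartheta\in(0,1)$ independent of $(t,x)$.

By \eqref{e:dual}, $-\partial_tv=(\chi_R\cL\phi/x)'$. For $x>x_0t$ we apply the
same argument to $v$ at fixed $x$, up to the time $\min\{T,x/x_0\}$, using
\eqref{e:superv} and \eqref{e:vlayer}. For $x\le x_0t$ we use \eqref{e:vlayer}
directly. After decreasing $\vartheta$, we obtain $S\le S-\vartheta(S-S')$. Hence
$S=S'$, that is, $S\le\|\phi_T\|_T$.
\end{proof}

\subsection{Uniqueness of coarsening solutions}

\begin{proposition}\label{prop:unique}
For $0<\eps\le\eps_0$ there is at most one coarsening solution.
\end{proposition}

\begin{proof}
Let $f,\tilde f$ and $\mu$ be as above. Fix $T>0$ and
$\varphi\in C_c^\infty(0,\infty)$. For small $\delta>0$ let
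$\varphi_\delta(x):=\int_0^x\min\{z/\delta,1\}\dd z$, and take the terminal datum
\[
 \phi_T:=\varphi-a\,\varphi_\delta,\qquad a:=\pi_T(\varphi)/\pi_T(\varphi_\delta).
\]
Since $\pi_T(\varphi_\delta)\ge M_{1/3}(\nu_T)-\delta^{1/3}M_0(\nu_T)$, we have
$|a|\le a_*$ with $a_*$ independent of $\delta,\eta,t_0$. Thus
$\|\phi_T\|_T\le N_\delta$, with $N_\delta$ independent of $\eta$ and $t_0$. By
Proposition~\ref{prop:dual}, the dual solution satisfies
$\|\phi_t\|_t\le N_\delta$ on $[t_0,T]$.

The function $r$ does not change for $x>2R$. So $\phi'$ is bounded, and it is
Lipschitz in $(t,x)$. Hence $\phi$ is admissible as a time-dependent test function
in \eqref{e:diff}. With \eqref{e:dual} and $\int x\dd\mu_t=0$ we get
\begin{equation}\label{e:errors}
 \frac{\mathrm d}{\mathrm dt}\int\phi_t\dd\mu_t
 =\int\big[(L_{\bar f_t}-L_{\nu_t})\phi-\eps U\bar p_t(\phi)
 +(1-\chi_R)\cL_t\phi\big]\dd\mu_t .
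\end{equation}
We claim that the right-hand side tends to zero uniformly on $[t_0,T]$ as
$\eta\to0$. Let $C'$ denote constants independent of $\eta$, and set
$k(y):=y^{2/3}+y^{4/3}$. By Lemma~\ref{lem:moments}, every function $\xi$ with
$|\xi|+y|\xi'|\le k$ satisfies
\[
 \Big|\int\xi\dd(\bar f_t-\nu_t)\Big|\le\int|\xi-S_\eta\xi|\dd\bar f_t\le C'\eta^{2/3}.
\]
Since $|r|\le C'$, this applies to $K(x,\cdot)\Delta\phi(x,\cdot)/(C'k(x))$ and
to $y^{1/3}\phi'/C'$. As $\pi_t(\phi_t)=0$, the first two terms in
\eqref{e:errors} are $O(\eta^{2/3})$. The third is $O(R^{-2/3})$, because
$|\cL_t\phi|\le C'x^{4/3}$ for $x\ge R$ and the second moments are bounded. This
proves the claim.

By \eqref{e:Pi} and scaling,
$|\phi_t(x)|\le CN_\delta t^{2-\theta}\big((x/t)^{2/3}+(x/t)^2\big)$. So
Lemma~\ref{lem:moments} gives
$|\int\phi_{t_0}\dd\mu_{t_0}|\le CN_\delta t_0^{1-\theta}$. Integrating
\eqref{e:errors} and letting $\eta\to0$, we obtain
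\[
 \Big|\int\varphi\dd\mu_T\Big|\le a_*\Big|\int\varphi_\delta\dd\mu_T\Big|
 +CN_\delta\,t_0^{1-\theta}.
\]
Let $t_0\to0$ and then $\delta\to0$. Since $\theta<1$ and
$\int\varphi_\delta\dd\mu_T\to\int x\dd\mu_T=0$, it follows that $\mu_T=0$.
\end{proof}

\section{Proof of the main results}\label{S:limit}

Replacing $n(t)$ by $n(t/\bar\varrho)/\bar\varrho$ and $\omega$ by
$\omega/\bar\varrho$ preserves \eqref{e:CF} and the value of $\eps$. So we assume
that $\bar\varrho=1$. In this section $\eps>0$ is arbitrary, and constants may
depend on $\omega$ and on the initial datum.

\subsection{A priori estimates for the discrete system}
Let $\beta_{ij}:=\omega_i\omega_j/\omega_{i+j}$. As $j\to\infty$, we have
$\log(1/\omega_j)\sim\frac32\sigma j^{2/3}$ and, uniformly in $i\ge j$,
\[
 \log(\omega_i/\omega_{i+j})\le(2^{2/3}-1+o(1))\,\tfrac32\sigma j^{2/3}.
\]
Since $2^{2/3}-1<1$, there are $c_0>0$ and $l_*$ such that
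\begin{equation}\label{e:beta}
 \omega_j+\beta_{ij}\le Ce^{-4c_0j^{2/3}}\ \text{ for }j\le i,\qquad
 \sigma_l\ge\max\{c_0l^{-1/3},l^{-1}\}\ \text{ for }l\ge l_* .
\end{equation}
We separate droplets from vapour by the size of their density. Let
\[
 \tau_l:=C_0e^{-c_0l^{2/3}},\qquad\cB:=\{l:n_l>4\tau_l\},\qquad
 m_k:=\sum_{l\in\cB}l^kn_l,\qquad Y:=\sum_l l^{4/3}n_l .
\]
The constant $C_0$ is chosen large. In particular, $\tau_l\ge\varrho_0$ for
$l\le l_*$, and $\tau_l\ge\omega_l\exp(1+3c_0l^{2/3})$ for all $l$. The latter
implies
\begin{equation}\label{e:Flower}
 m_{2/3}\le C\cF .
\end{equation}
If $i\in\cB$, then either $i+j\in\cB$ or $n_{i+j}\le4\tau_i<n_i$. Hence, for $k\ge0$,
\begin{equation}\label{e:shift}
 \sum_{i\in\cB,\,i\ge j}i^kn_{i+j}\le2\sum_{i\in\cB,\,i\ge j}i^kn_i .
\end{equation}
Finally, we measure the supersaturation by $h: =\sqrt{n_1/\omega_1}-1$, which is
bounded on $\cM$.

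\begin{lemma}[Estimates by the dissipation]\label{lem:diss}
For $n\in\cM$ with $Y<\infty$ the following hold.
\begin{enumerate}[(i)]
\item $m_{2/3}^2\le\varrho_0m_{1/3}\le C\sqrt\cD$.
\item $\sum_{j\le i}i^{1/3}j|J_{ij}|\le C\sqrt\cD$. The part of this sum with
$j>k$ and $\{i,j\}\not\subset\cB$ is at most $\delta_k\sqrt\cD$, where
$\delta_k\to0$ as $k\to\infty$, independently of $n$. Moreover,
\[
 \sum_{j\le i,\ i,j\in\cB}i^{1/3}j\,b_{ij}n_{i+j}\le Cm_{2/3}^4 .
\]
\item $|\sqrt{n_l}-(1+h)^l\sqrt{\omega_l}|\le Cl(1+|h|)^l\sqrt\cD$ for all $l$.
\item If $L>0$ and $\sum_{l\in\cB,\,l\ge L}ln_l\ge\frac12$, then
\[
 -CY\sqrt\cD\le h\le CY\sqrt\cD+CL^{-1/3}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The first inequality is Cauchy--Schwarz. For the second we use
$\Phi(a,b)\ge b\psi(a/b)\ge sa-e^sb$ with $s=c_0j^{2/3}$. By \eqref{e:beta},
\[
 2\cD\ge\sum_{j\in\cB}j^{-1/3}\sum_{i\in\cB,\,i\ge j}i^{1/3}
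 \big(c_0j^{2/3}n_in_j-Ce^{-3c_0j^{2/3}}n_{i+j}\big).
\]
Here $C$ does not depend on $C_0$, and $n_j>4\tau_j$. By \eqref{e:shift}, the
negative terms are at most half of the positive ones if $C_0$ is large. So
$\cD\ge cm_{1/3}^2$.

(ii) We have $(a-b)^2\le(a+b)\Phi(a,b)$. By Cauchy--Schwarz and \eqref{e:K}, the
sum over the pairs $k<j\le i$ with $\{i,j\}\not\subset\cB$ is at most
\[
 C\sqrt\cD\,\Big(\sum ij^{5/3}(n_in_j+\beta_{ij}n_{i+j})\Big)^{1/2}
 \le C\sqrt\cD\,\Big(\varrho_0\sum_{l>k}l^{5/3}\tau_l\Big)^{1/2}.
\]
In the second step we used $n_j\le4\tau_j$ or $n_i\le4\tau_i$, together with
$ij^{5/3}\le i^{5/3}j$ in the latter case. For $i,j\in\cB$, the coagulation terms
sum to at most $Cm_{2/3}^2$. By \eqref{e:beta} and \eqref{e:shift}, the
fragmentation terms sum to at most
\[
 Cm_{2/3}\sum_{j\in\cB}j^{2/3}e^{-4c_0j^{2/3}}\le Cm_{2/3}\sum_{j\in\cB}n_j^3\le Cm_{2/3}^4 .
\]
Now take $k=0$ and use (i) and $m_{2/3}\le\varrho_0$.

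(iii) Write $\|d\|^2:=\sum_l l^{1/3}d_l^2$. Since
$\Phi(a,b)\ge4(\sqrt a-\sqrt b)^2$, the monomer reactions give
\begin{equation}\label{e:d}
 \|d\|\le C\sqrt\cD,\qquad\text{where}\quad
 d_l:=(1+h)\sqrt{n_l}-e^{\sigma_l/2}\sqrt{n_{l+1}} .
\end{equation}
Solving this recursion, we find
\[
 \sqrt{n_l}-(1+h)^l\sqrt{\omega_l}=-\sum_{k<l}(1+h)^{l-1-k}\sqrt{\omega_l/\omega_k}\;d_k ,
\]
and $\omega_l/\omega_k\le C$ for $k\le l$.

(iv) Let $e_l:=(\sqrt{n_l}-\sqrt{\tau_l})_+$. Then $e_l=0$ for $l\le l_*$, and
$e_l^2\ge n_l/4$ on $\cB$. By H\"older's inequality and the hypothesis,
$\|e\mathbf 1_{l\ge L}\|\ge c/Y$.

Suppose that $h<0$. For $l\ge l_*$, \eqref{e:beta} gives
$e^{-\sigma_l}\tau_l\le\tau_{l+1}$ and $e^{-\sigma_l}(l+1)^{1/3}\le l^{1/3}$. So
\eqref{e:d} yields
\[
 (l+1)^{1/6}e_{l+1}\le l^{1/6}\big((1+h)e_l+|d_l|\big).
\]
Taking $\ell^2$ norms, we get $|h|\,\|e\|\le\|d\|$, whence $|h|\le CY\sqrt\cD$.

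Suppose that $h\ge CL^{-1/3}$, with $C$ so large that $e^{\sigma_l/2}\le1+h/2$
for $l\ge L$. Since $\tau$ decreases, \eqref{e:d} yields
$(1+h)e_l\le(1+h/2)e_{l+1}+|d_l|$ for $l\ge L$. Hence
$\frac h2\|e\mathbf 1_{l\ge L}\|\le\|d\|$, and $h\le CY\sqrt\cD$.
\end{proof}

The next estimate says that the free energy is dissipated either by collisions
of droplets, or by their exchange of mass with a vapour that is not saturated.

\begin{proposition}[Energy--dissipation estimate]\label{prop:EED}
There is $c>0$ such that every $n\in\cM$ with $Y<\infty$ satisfies
\[
 \cD\ge c\min\{\cF^4,\ \cF^{4/3}Y^{-2}\}.
\]
\end{proposition}

\begin{proof}
Note that $\cF>0$ on $\cM$, because $\varrho_0\ne\varrho_s$. If the claim fails,
there is a sequence in $\cM$ along which $\cD=o(\cF^4)$ and
$Y\sqrt\cD=o(\cF^{2/3})$. Then $\cD\to0$, and $m_{2/3}=o(\cF)$ by
Lemma~\ref{lem:diss}(i). Along a subsequence $h\to h_*$, and
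$n_l\to(1+h_*)^{2l}\omega_l$ by Lemma~\ref{lem:diss}(iii). This limit has finite
mass, so $h_*\le0$. By dominated convergence,
$\limsup\sum_{l\notin\cB}ln_l\le\varrho_s$, and hence $\liminf m_1\ge1$.

Take $L=\cF^{-3}$. The droplets of size less than $L$ carry a mass of at most
$L^{1/3}m_{2/3}=o(1)$. So Lemma~\ref{lem:diss}(iv) applies and gives
\[
 -o(\cF^{2/3})\le h\le o(\cF^{2/3})+C\cF .
\]
The lower bound shows that $h_*=0$. Thus $\cF\to0$ by continuity, and then
$h=o(\cF^{2/3})$.

Let $k:=\cF^{-1/12}$. For $l\le k$, Lemma~\ref{lem:diss}(iii) gives
$|\sqrt{n_l}-\sqrt{\omega_l}|\le Cl(|h|+\sqrt\cD)$. From
$\psi(a)\le C(1+\log_+a)(\sqrt a-1)^2$ we get
$\omega_l\psi(n_l/\omega_l)\le Cl(\sqrt{n_l}-\sqrt{\omega_l})^2$. Using
\eqref{e:Fupper} for $l>k$, we arrive at
\[
 \cF\le Ck^4(h^2+\cD)+C\sum_{l>k}l\tau_l+Cm_{2/3}=o(\cF),
\]
which is a contradiction.
\end{proof}

\begin{corollary}[Coarsening scale]\label{cor:rate}
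Under the hypotheses of Theorem~\ref{thm:limit},
\[
 \cF(n(t))\le C(1+t)^{-1/3}\qquad\text{and}\qquad Y(t)\le C(1+t)^{1/3}.
\]
\end{corollary}

\begin{proof}
For finitely supported sequences $\phi$, equation \eqref{e:CF} gives
\begin{equation}\label{e:weakCF}
 \frac{\mathrm d}{\mathrm dt}\sum_l\phi(l)n_l=\frac12\sum_{i,j}\Delta\phi(i,j)J_{ij}.
\end{equation}
By \eqref{e:K} and \eqref{e:beta}, the sum $\sum_{j\le i}i^{1/3}j|J_{ij}|$ is
bounded on $\cM$. So \eqref{e:weakCF} extends to bounded $\phi$. By conservation
of mass it extends to $l^{4/3}$ continued linearly beyond a finite size, and by
dominated convergence to $\phi(l)=l^{4/3}$. Thus $Y$ is finite, and
Lemma~\ref{lem:diss}(ii) and Proposition~\ref{prop:EED} give
\[
 \dot Y\le C\sqrt\cD\le C\cD\,\big(\cF^{-2}+Y\cF^{-2/3}\big).
\]
The function $\cF(n(t))$ is continuous, and $\cD\dd t\le-\mathrm d\cF$ by
\eqref{e:EDI}. Hence $\int_0^\infty\cD\cF^{-2/3}\dd t\le C$ and
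$\int_0^t\cD\cF^{-2}\dd s\le1/\cF(n(t))$. Gronwall's lemma yields $Y\le C/\cF$.

Inserting this into Proposition~\ref{prop:EED} gives $\cD\ge c\cF^4$, and the
bound on $\cF$ follows. Then
$\int_t^{2t}\sqrt\cD\dd s\le(t\cF(n(t)))^{1/2}\le Ct^{1/3}$. Summing over dyadic
intervals in $\dot Y\le C\sqrt\cD$ gives the bound on $Y$.
\end{proof}

\subsection{Passage to the limit: Proof of Theorem~\ref{thm:limit}}
Below, $n$, $h$, $\cB$ and $\cD$ are evaluated at time $\lambda t$, and $t$ ranges
over a compact interval in $(0,\infty)$. Define
\[
 f^\lambda_t:=\lambda\sum_{l\in\cB}n_l\,\delta_{l/\lambda},\qquad
 D_\lambda(t):=\lambda^{2/3}\sqrt\cD .
\]

\emph{Step 1: Compactness.}
By \eqref{e:EDI} and Corollary~\ref{cor:rate}, $D_\lambda$ is bounded in
$L^2_{\rm loc}(0,\infty)$. With \eqref{e:Flower} and Lemma~\ref{lem:diss}(i),
\begin{equation}\label{e:bounds}
 M_{2/3}(f_t^\lambda)\le Ct^{-1/3},\quad
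 M_{4/3}(f_t^\lambda)\le C(t+\lambda^{-1})^{1/3},\quad
 M_{1/3}(f^\lambda_t)\le CD_\lambda(t).
\end{equation}
Since $\cF\to0$, we have $n_l\to\omega_l<4\tau_l$ for each $l$. So each fixed $l$
eventually lies outside $\cB$. By dominated convergence,
$\sum_{l\notin\cB}\varphi(l/\lambda)ln_l\to\varrho_s\varphi(0)$ for bounded
continuous $\varphi$. In particular $M_1(f_t^\lambda)\to1$. The sizes
$l\notin\cB$ of order $\lambda$ contribute less than any power of $\lambda^{-1}$,
and we ignore them.

For $\phi\in C_c^\infty(0,\infty)$, identity \eqref{e:weakCF} gives
\begin{equation}\label{e:rescaled}
 \frac{\mathrm d}{\mathrm dt}\,\lambda\sum_l\phi\Big(\frac l\lambda\Big)n_l
 =\frac{\lambda^2}2\sum_{i,j}\Delta\phi\Big(\frac i\lambda,\frac j\lambda\Big)J_{ij}.
\end{equation}
For $y\le x$ we have $|\Delta\phi(x,y)|\le Cy\min\{x,1\}\le Cx^{1/3}y$. So the
right-hand side is at most $CD_\lambda$ in absolute value, by
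Lemma~\ref{lem:diss}(ii). By Arzel\`a--Ascoli, a subsequence satisfies
$f_t^\lambda\to f_t$ vaguely, locally uniformly in $t>0$. The first two bounds in
\eqref{e:bounds} make the measures $xf_t^\lambda$ tight on $(0,\infty)$. This
proves \eqref{e:conv} and $M_1(f_t)=1$. By Fatou's lemma,
$M_{2/3}(f_t)\le Ct^{-1/3}$, $M_{4/3}(f_t)\le Ct^{1/3}$ and
$M_{1/3}(f_t)\in L^2_{\rm loc}$.

\emph{Step 2: The small clusters.}
By \eqref{e:bounds}, the hypothesis of Lemma~\ref{lem:diss}(iv) holds with
$L=\delta\lambda$, for small $\delta$ and large $\lambda$. Hence
$\lambda^{1/3}|h|\le C(1+D_\lambda)$. Along a further subsequence,
$2\lambda^{1/3}h\rightharpoonup\sigma u$ in $L^2_{\rm loc}$ for some function $u$.
For fixed $j$, Lemma~\ref{lem:diss}(iii) gives
\[
 n_j=\omega_j(1+2jh)+O(h^2+\sqrt\cD).
\]
As $h\to0$ uniformly, \eqref{e:quasi} follows with this $u$.

\emph{Step 3: The limit equation.}
Fix $k$ and split the sum in \eqref{e:rescaled} into three parts.

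First consider the pairs with $\min\{i,j\}\le k$. By symmetry we may take
$j\le k$ and drop the factor $\frac12$. For large $\lambda$ we have
$\lambda\Delta\phi(i/\lambda,j/\lambda)=j\xi_\lambda(i/\lambda)$, where the
functions $\xi_\lambda$ are supported in a fixed compact subset of $(0,\infty)$ and
converge to $\phi'$ in $C^1$. After a shift of the index, the contribution of $j$ is
\[
 j\lambda\sum_in_i\Big[\xi_\lambda\Big(\frac i\lambda\Big)a_{ij}n_j
 -\xi_\lambda\Big(\frac{i-j}\lambda\Big)a_{i-j,j}\,\omega_j\frac{\omega_{i-j}}{\omega_i}\Big].
\]
For $i=\lambda x$ with $x$ in a compact set,
\[
 a_{ij}\sim\Big(\frac{\lambda x}j\Big)^{1/3},\qquad
 \frac{a_{i-j,j}}{a_{ij}}=1+O(\lambda^{-1}),\qquad
 \frac{\omega_{i-j}}{\omega_i}=1+\frac{j\sigma+o(1)}{(\lambda x)^{1/3}}.
\]
So this contribution equals
\[
 j^{2/3}\int\big(\lambda^{1/3}(n_j-\omega_j)x^{1/3}-j\sigma\omega_j\big)\phi'\dd f_t^\lambda
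 +o(1)\big(1+\lambda^{1/3}|n_j-\omega_j|\big).
\]
By Steps 1 and 2, it converges weakly in $L^2_{\rm loc}$ to
$\sigma j^{5/3}\omega_j\int(ux^{1/3}-1)\phi'\dd f_t$.

Next consider the pairs with $\min\{i,j\}>k$ and $\{i,j\}\not\subset\cB$. By
Lemma~\ref{lem:diss}(ii), they contribute at most $C\delta_kD_\lambda$.

For large $\lambda$, the remaining pairs are exactly those with $i,j\in\cB$. Their
fragmentation terms are $O(\lambda^{2/3}m_{2/3}^4)=O(\lambda^{-2/3})$. Their
coagulation terms sum to $\frac12\iint K\Delta\phi\dd f_t^\lambda\dd f_t^\lambda$.
We have $K|\Delta\phi|\le Cx^{2/3}y^{2/3}$, and by \eqref{e:bounds}
\[
 \int_{(0,\delta)\cup(1/\delta,\infty)}x^{2/3}\dd f^\lambda_t\le C\delta^{1/3}(1+D_\lambda).
\]
So this double integral converges in $L^1_{\rm loc}$ to the one for $f_t$.

Letting $\lambda\to\infty$ and then $k\to\infty$, we obtain \eqref{e:weak} for
$\phi\in C_c^\infty(0,\infty)$, with $\eps$ as in \eqref{e:eps} and $u$ from Step 2.

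\emph{Step 4: Identification of $u$.}
The functions $uM_{1/3}$ and $M_{1/3}M_{2/3}$ are locally integrable in time, and
$K|\Delta\phi|\le8\|\phi'\|_\infty x^{2/3}y^{1/3}$ if $\phi(0)=0$. By dominated
convergence, \eqref{e:weak} extends to all $\phi\in C^1$ that vanish near $0$ and
have bounded derivative. Choose such functions with $0\le\phi'\uparrow1$. Then
$\Delta\phi\to0$ and $\int\phi\dd f_t\to1$. By monotone convergence,
\[
 \int_s^tM_0(f_\tau)\dd\tau=\int_s^tu(\tau)M_{1/3}(f_\tau)\dd\tau<\infty
 \qquad\text{for }0<s<t .
\]
So $M_0$ is locally integrable and $u=M_0/M_{1/3}$ almost everywhere. One more
application of dominated convergence gives \eqref{e:weak} for all test functions
in Definition~\ref{def:sol}. \qed

\subsection{Self-similarity: Proof of Theorems~\ref{thm:unique} and~\ref{thm:main}}
Let $0<\eps\le\eps_0$. Choose any $\omega$ as in Assumption~\ref{ass:rates}, and
choose $\varrho_0$ so that \eqref{e:eps} holds. Theorem~\ref{thm:limit}, applied
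to pure monomer data, yields a coarsening solution $f$. By
Proposition~\ref{prop:unique} it is the only one, so $f^{(\lambda)}=f$ for all
$\lambda>0$. Thus $f$ is self-similar with profile $g_\eps:=f_1$, whose moments
are bounded by Lemma~\ref{lem:moments}. This proves Theorem~\ref{thm:unique}.

Under the hypotheses of Theorem~\ref{thm:main} we have $\eps\le\eps_0$. So all
subsequential limits in Theorem~\ref{thm:limit} equal $f$, and \eqref{e:conv} and
\eqref{e:quasi} hold for the whole family $\lambda\to\infty$. The first assertion
is \eqref{e:conv} at $t=1$. For the second, note that
$u(t)=t^{-1/3}M_0(g_\eps)/M_{1/3}(g_\eps)$, and test \eqref{e:quasi} with
$t^{1/3}\mathbf 1_{[1,2]}(t)$. \qed

\appendix

\section{Proof of Lemma~\ref{lem:kernel}}\label{S:app}

All functions of $x$ are evaluated at $x=1$. Put $s:=y^{1/3}$, $\zeta:=1/s$ and
$q:=(1+y)^{-1/3}$. Then
\begin{gather*}
 K=2+s+\zeta,\qquad K_x=\tfrac13(\zeta-s),\qquad K_{xx}=\tfrac29(2s-\zeta),\\
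 \tilde K:=K-K_x=2+\tfrac23\zeta+\tfrac43s\le\tfrac43K .
\end{gather*}
Let $P:=\partial_x\Delta\phi$ and $E:=\partial_x(\Delta\phi/x)=P-\Delta\phi$.
Direct computation gives
\begin{align}
 \Delta\phi&=\int_1^{1+y}v+y\int_y^{1+y}v,\qquad P=\int_1^{1+y}r,\label{e:A1}\\
 E&=\int_0^1z\,r(y+z)\dd z-v(1)\label{e:A2}\\
  &=(1+y)v(1+y)-v(1)-y\int_y^{1+y}v,\label{e:A3}
\end{align}
and
\begin{align}
 \partial_x(K\Delta\phi/x)&=\tilde KE+K_xP,\label{e:A4}\\
 \partial_x^2(K\Delta\phi)&=K\big(r(1+y)-r(1)\big)+2K_xP+K_{xx}\Delta\phi\label{e:A5}\\
 &=K\big(r(1+y)-r(1)\big)+(2K_x+K_{xx})P-K_{xx}E.\label{e:A6}
\end{align}
By the hypotheses on $r$ and $v$,
\[
 |P|\le Ay+4B(1-q),\qquad|\Delta\phi|\le Ay+3Bs^2,\qquad
 |E+v(1)|\le\tfrac12A+\tfrac43BI,
\]
where
\[
 I(y):=\int_0^1z(y+z)^{-4/3}\dd z=\tfrac32(1+y)^{2/3}-\tfrac92y^{2/3}+3yq .
\]
We also use $1-q\le y/3$ and $\Psi(y)\le\min\{1,\frac14(1+y),\frac12y\}$. For
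$y\ge1$ we use $I\le\frac12\zeta^4$ and $q\ge\zeta-\frac13\zeta^4$.

\emph{The first inequality.}
In each of three ranges of $y$ we write \eqref{e:A4} as $-\kappa v(1)$, with
$0\le\kappa\le3K$, plus a remainder bounded by $\kappa(\frac12A+B)+k_0A+k_1B$. It
then suffices to check that
\[
 k_0\le\tfrac18+\tfrac13y^{4/3}\qquad\text{and}\qquad k_1+\tfrac{17}4\Psi\le1 .
\]
For $y\ge\frac18$ we use \eqref{e:A2}, with $\kappa=\tilde K$ and
\[
 k_0=|K_x|y=\tfrac13s^2|1-s^2|,\qquad k_1=\tilde K\big(\tfrac43I-1\big)+4|K_x|(1-q).
\]
The bound on $k_0$ is clear.

(a) Let $y\ge1$. The terms of order $1/\zeta$ cancel, and
\[
 k_1\le p_1(\zeta):=-\tfrac{10}3-2\zeta+\tfrac43(\zeta^2+\zeta^3+\zeta^4).
\]
The polynomial $p_1$ is convex, with $p_1(0)=-\frac{10}3$, $p_1(3^{-1/3})<-3.32$
and $p_1(1)=-\frac43$. Hence $p_1+\frac{17}4\le1$ for $y\ge3$. For $1\le y\le3$,
the convex function $p_1+\frac{17}{16}(1+\zeta^{-3})$ is at most $1$, because
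this holds at both endpoints.

(b) Let $\frac18\le y\le1$. Then $3.8\le\tilde K\le4$ and
$4|K_x|(1-q)\le\frac49s^2(1-s^2)\le\frac19$. The function $I$ is convex, with
$I(\frac18)<0.8582$ and $I(1)<0.2623$. So $\frac43I-1\le0.145-0.9(y-\frac18)$, and
\[
 k_1\le0.7-3.4\big(y-\tfrac18\big)\le1-\tfrac{17}8y .
\]

(c) Let $y<\frac18$. We use \eqref{e:A3}. For $z\in[\frac18,1]$ we substitute
$z^2v(z)=v(1)-\int_z^1\xi r(\xi)\dd\xi$. This gives
\begin{align*}
 E+(1+7y)v(1)&=(1+y)v(1+y)-y\int_y^{1/8}v-y\int_1^{1+y}v\\
 &\quad+y\int_{1/8}^1z^{-2}\int_z^1\xi r(\xi)\dd\xi\dd z .
\end{align*}
The inner integral is bounded by $\frac12A(1-z^2)+2B(1-z^{2/3})$. Evaluating the
integrals, we bound the absolute value of the right-hand side by
\[
 (1+7y)\big(\tfrac12A+B\big)+\tfrac18Ay+B\big(3s^2-5s^3-(1-3y)(1-q)\big).
\]
So we may take $\kappa=(1+7y)\tilde K\le3K$ and
\[
 k_0=\tfrac1{12}s^2(1+s)(1+2s)+\tfrac13s^2(1-s^2)\le\tfrac18,\qquad
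 k_1=\tilde K(3s^2-5s^3)+\tfrac1{12}.
\]
Finally,
\[
 k_1+\tfrac{17}8y=2s+\tfrac83s^2-\tfrac{31}8s^3-\tfrac{20}3s^4+\tfrac1{12}
 \le\tfrac52s-\tfrac{20}3s^4+\tfrac1{12}
 \le\tfrac{15}8\big(\tfrac3{32}\big)^{1/3}+\tfrac1{12}<1 .
\]

\emph{The second inequality.}
We write $\partial_x^2(K\Delta\phi)$ as $-Kr(1)$ plus a remainder bounded by
$K(A+\frac43B)+l_0A+\frac43l_1B$. We must check that
\[
 l_0\le\tfrac13+\tfrac13y^{4/3}\qquad\text{and}\qquad l_1+\tfrac{17}6\Psi\le\tfrac13 .
\]

(d) Let $y\ge1$. We use \eqref{e:A6}, together with $|2K_x+K_{xx}|\le\frac29s$,
$K_{xx}\ge0$ and $|E|\le A+\frac43B(\frac34+I)$. This gives
$l_0=\frac29s^4+\frac49s\le\frac13+\frac13s^4$ and
\[
 l_1=K(q^4-1)+\tfrac23s(1-q)+\tfrac29(2s-\zeta)\big(\tfrac34+I\big).
\]
Since $Kq^4\le\zeta^3(1+\zeta)/(1-\zeta+\zeta^2)\le\frac{20}9\zeta^3$, we obtain
\[
 l_1\le p_2(\zeta):=-\tfrac83-\tfrac76\zeta+\tfrac83\zeta^3 .
\]
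The polynomial $p_2$ is convex for $\zeta\ge0$, with $p_2(0)=-\frac83$,
$p_2(3^{-1/3})<-2.58$ and $p_2(1)=-\frac76$. As in (a), it follows that
$p_2+\frac{17}6\le\frac13$ for $y\ge3$, and that
$p_2+\frac{17}{24}(1+\zeta^{-3})\le\frac13$ for $1\le y\le3$.

(e) Let $y\le1$. We use \eqref{e:A5}, which gives
\begin{align*}
 l_0&=\tfrac23s^2(1-s^2)+\tfrac29|2s^4-s^2|\le\tfrac13+\tfrac13s^4,\\
 l_1&=-K(1-q^4)+2(\zeta-s)(1-q)+\tfrac12|2s^3-s| .
\end{align*}
Since $q>0.79$, we have $1-q\le\frac38(1-q^4)$. By concavity, $1-q^4\ge0.6y$.
Moreover $K-\frac34(\zeta-s)\ge3$ and $\frac12|2s^3-s|\le\frac14(1+y)$. Therefore
\[
 l_1\le-1.8y+\tfrac14(1+y)\le\tfrac13-\tfrac{17}{12}y .
\]
This completes the proof. \qed

\end{document}
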